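\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\Q{\mathbb Q}
\def\C{\mathbb C}\def\K{\mathbb K}\def\F{\mathbb F}
\def\Lm{\Lambda}\def\Om{\Omega}\def\Ga{\Gamma}
\def\hi{\hat i}\def\oC{\overline C}

\title{Multiple closed geodesics on Finsler compact space forms\\ without curvature or index conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M=S^n/\Ga$ be a compact space form, $n\ge2$. We show that if a Finsler metric on $M$ has finitely many closed geodesics and $h\ne1$ generates $\Ga$, then the energy is equivariantly perfect on the loops of the class $[h]$. As a consequence, when $\Ga$ is not cyclic, every Finsler metric on $M$, bumpy or not, has infinitely many closed geodesics. For bumpy metrics and $n\neq3$ we find infinitely many in each class $[h]$ with non-cyclic centralizer. We also prove that every bumpy metric has at least $\min\{2[\frac{n+1}2],6\}$ closed geodesics if $\Ga\ne1$, and at least $\min\{2[\frac{n+1}2],4\}$ if $\Ga=1$. This is the optimal bound on all non-simply connected space forms of dimension at most $6$, and on $S^3$ and $S^4$.
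\end{abstract}

\section{Introduction}

Let $M=S^n/\Ga$ be a compact space form, so that $n\ge2$ and $\Ga\subset O(n+1)$ is a finite group acting freely on the sphere. We ask how many closed geodesics a Finsler metric $F$ on $M$ must have, in total and in a given free homotopy class, when nothing is assumed about curvature or Morse indices.

Closed geodesics are the non-constant critical points of the energy
$$E(\gamma)=\frac12\int_0^1F(\gamma,\dot\gamma)^2dt$$
on the space $\Lm M$ of $H^1$ loops, on which $S^1=\R/\Z$ acts by time shifts. The iterates of $c$ are $c^m(t)=c(mt)$, and $c$ is {\it prime} if it is not an iterate of a shorter closed geodesic. We always count $S^1$-orbits of prime closed geodesics. Such a geodesic is counted for the class $[h]$ if one of its iterates lies in the corresponding component $\Lm_hM$. The metric is {\it bumpy} if all closed geodesics are non-degenerate. We write $i(c)$ for the Morse index and $\hi(c)=\lim i(c^m)/m$ for the mean index, and we put
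$$N=2\left[\frac{n+1}2\right].$$

Katok's metrics on $S^n$ have exactly $N$ closed geodesics \cite{Kat,Zil2}. They descend to $S^n/\Ga$ whenever $\Ga$ is cyclic, again with exactly $N$. Anosov \cite{Ano} conjectured that $N$ is the least possible number on $S^n$. The same bound for $S^n/\Ga$ is called the generalized Anosov--Katok conjecture in \cite{LQ}. Bangert and Long \cite{BL} settled the case of $S^2$. Building on \cite{Tai,LX}, Liu, Long and Xiao \cite{LLX} found two closed geodesics in every nontrivial class of every bumpy space form.

Larger bounds have required curvature or index hypotheses; see \cite{DLW,GGM,Liu,LW,AM}. Most recently, Liu and Qi \cite{LQ} obtained $\frac{n+5}2$ closed geodesics for bumpy metrics with $n$ odd, provided that no contractible closed geodesic has index zero. Their paper also describes the corresponding results of Duan--Qi and Duan--Xie on spheres, which need the same proviso even on $S^3$. For Riemannian metrics on spheres, infinitely many closed geodesics have been obtained in \cite{OAI,CDZ}. Those proofs use the reversal of loops, which is not a symmetry of a general Finsler metric.

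Our first result replaces the resonance identity of \cite{LLX}, which is an equality of averages, by an equality in each degree. Here $\oC_*(E,c)$ is the rational $S^1$-critical module of $c$.

\begin{theorem}\label{T1}
Let $\Ga$ be cyclic with generator $h\ne1$, and let $F$ be any Finsler metric on $M=S^n/\Ga$ with finitely many closed geodesics. Then $\oC_q(E,c)=0$ for all odd $q$ and all closed geodesics $c\in\Lm_hM$, and
$$\sum_{S^1\cdot c\,\subset\Lm_hM}\dim\oC_q(E,c)=\dim H_q^{S^1}(\Lm_hM;\Q)\qquad\text{for all }q\ge0.$$
\end{theorem}

The case $q=0$ leads to the following theorem, in which $F$ need not be bumpy.

\begin{theorem}\label{T2}
If $\Ga$ is not cyclic, then every Finsler metric on $S^n/\Ga$ has infinitely many closed geodesics.
\end{theorem}

In the setting of \cite{LLX} we can also prescribe the homotopy class.

\begin{theorem}\label{T3}
Let $n\ne3$ and suppose that the centralizer of $h\in\Ga$ is not cyclic. Then every bumpy Finsler metric on $S^n/\Ga$ has infinitely many closed geodesics of the class $[h]$. In particular, if $n\ne 3$ and $\Ga$ is not cyclic, every bumpy metric has infinitely many non-contractible closed geodesics.
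\end{theorem}

The last theorem concerns the cyclic groups, for which $N$ cannot be improved.

\begin{theorem}\label{T4}
Let $F$ be a bumpy Finsler metric on $M=S^n/\Ga$.

(i) There are at least $\min\{N,6\}$ closed geodesics if $\Ga\neq1$, and at least $\min\{N,4\}$ if $\Ga=1$.

(ii) There are at least $N$ closed geodesics, unless some contractible prime closed geodesic $c$ has $i(c)\equiv n\pmod 2$ and $\hi(c)<1$.

(iii) If there are finitely many closed geodesics, then each non-contractible prime one generates $\pi_1(M)$ and has even index. If moreover no prime closed geodesic is contractible, every class $[h]$ contains at least $N$ closed geodesics.
\end{theorem}

\begin{remark}
(i) By Theorem \ref{T2} and Katok's examples, a compact space form admits a Finsler metric with finitely many closed geodesics if and only if its fundamental group is cyclic.

(ii) The generalized Anosov--Katok conjecture thus holds for all metrics when $\Ga$ is not cyclic. It holds for bumpy metrics when $n\le4$, and when $n\le6$ and $\Ga\ne1$. We do not prove the whole conjecture. For cyclic $\Ga$, degenerate metrics are left open, and so is the exceptional case of Theorem \ref{T4}(ii) in higher dimensions. Theorems \ref{T1} and \ref{T4}(iii) assume finiteness on all of $M$, whereas Theorem \ref{T3} involves only the class $[h]$.

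(iii) Several ideas are borrowed. Combining Smith theory with a bound on the lifetime of homology classes goes back to Shelukhin \cite{She}. Passing from one extremal level to long intervals of extremal levels is due to \c Cineli, Ginzburg and G\"urel \cite{CGG}, and a related doubling argument appears in \cite{OAI,CDZ}. Theorem \ref{fill} below is proved in \cite{CDZ} for Riemannian metrics and $\F_2$ coefficients. Its second part is the resonance theorem of Hingston and Rademacher \cite{HR}; see also \cite{COS}. The threshold $1$ for the mean index occurs in work of Fan and Zhao \cite{FZ} on star-shaped hypersurfaces. Lemma \ref{one} is a version of the Kronecker argument of \cite{LX,LLX}.
\end{remark}

Section 2 proves Theorems \ref{T1} and \ref{T2}. Section 3 prepares the bumpy case; its main result is that the Morse-type numbers are eventually periodic. Section 4 proves Theorems \ref{T3} and \ref{T4}. The appendix proves Theorem \ref{fill}.

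Throughout, $[a]$ and $\{a\}$ are the integer and fractional parts of $a\in\R$, and $[c]$ is the class of a loop $c$. Equivariant (co)homology is that of the Borel construction. Covers of $M$ carry the lifted metric.

\section{Morse-type numbers of non-contractible closed geodesics on $(S^n/\Ga,F)$}

For a union $X$ of components of $\Lm=\Lm M$ put $X^t=\{\gamma\in X\mid\sqrt{2E(\gamma)}<t\}$. The positive critical values of $t$ are the lengths of closed geodesics. For a closed geodesic $c$ of length $t$,
$$\oC_*(E,c)=H_*\big((\Lm^t\cup S^1\cdot c)/S^1,\Lm^t/S^1;\Q\big)=H^{S^1}_*(\Lm^t\cup S^1\cdot c,\Lm^t;\Q).$$
We use three standard facts (see \cite{GM,Rad2,BL} and Section 2 of \cite{LLX}). In the last two, all iterates of $c$ are assumed to lie on isolated critical orbits.

\medskip
(F1) For a prime $p$, sublevel sets retract $\Z_p$-equivariantly onto finite dimensional manifolds of geodesic polygons. So Borel's localization theorem applies to them, and so does the Smith inequality $\dim H_*(A,B;\F_p)\ge\dim H_*(A^{\Z_p},B^{\Z_p};\F_p)$.

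(F2) Over any field, the total dimension of the local homology of the orbit $S^1\cdot c^m$ is bounded independently of $m$.

(F3) There is $n_c\in\N$ such that for every $m$ the modules $\oC_*(E,c^{m+n_c})$ and $\oC_*(E,c^m)$ agree up to an even shift of degree.
\medskip

We also need the following estimate, which holds for every Finsler metric.

\begin{theorem}\label{fill}
There is a constant $C$, depending only on $(M,F)$, such that for every coefficient field there is $\alpha\in[C^{-1},C]$ with the following properties.

(i) A class in $H_*(\Lm^t)$ which vanishes in $\Lm$ vanishes in $\Lm^{t+C}$.

(ii) The map $H_q(\Lm^t)\to H_q(\Lm)$ is onto if $q\le\alpha t-C$, and zero if $q\ge\alpha t+C$.
\end{theorem}

Put $d=n-1$ for odd $n$ and $d=2(n-1)$ for even $n$. By Taimanov \cite{Tai} (see Lemma 2.3 of \cite{LLX}), for $h\ne1$ the numbers $\bar\beta_q=\dim H_q^{S^1}(\Lm_hM;\Q)$ satisfy
\begin{equation}\label{beta}
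\sum_q\bar\beta_qs^q=\frac1{1-s^2}+\frac{s^d}{1-s^d}.
\end{equation}

Until the end of the proof of Theorem \ref{T1}, $\Ga$ is cyclic with generator $h\neq1$, $p$ is a prime dividing $|\Ga|$, and the coefficients are $\F_p$ unless indicated.

\begin{lemma}\label{betti}
For every $g\in\Ga$ we have $\sum_{q\le y}\dim H_q(\Lm_gM)=\frac N{n-1}y+O(1)$. The Poincar\'e series of $\Lm_hM$ is $1+s$ times a series in $s^2$.
\end{lemma}

\begin{proof}
Let $n$ be odd. Then $\Ga$ lies in a maximal torus of $SO(n+1)$. This torus acts on $M$, and multiplication by a path from $1$ to $g$ in it shows that $\Lm_gM\simeq\Lm_1M$. The torus also provides a unit vector field $V$ on the round $M$.

To a unit vector $v$ at $x\in S^n$ associate the loop which follows the great half circle from $x$ to $-x$ with initial direction $v$, and returns along the one with initial direction $V(x)$. As $v$ varies, these loops represent a generator of the polynomial algebra $H_*(\Om S^n)$. Concatenating $j$ of them maps the $j$-fold fibre product of the unit tangent bundle of $M$ to $\Lm_1M$. This map is fibre preserving over $M$, and is onto on $H_{j(n-1)}$ of the fibres. The unit tangent bundle is oriented and has a section, so the Serre spectral sequences of its fibre products have trivial coefficients and degenerate. The same then holds for $\Lm_1M\to M$. Hence every component has Poincar\'e series $(1+s+\dots+s^n)/(1-s^{n-1})$.

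Let $n$ be even, so that $M=\R P^n$ and $p=2$. The round energy is a perfect Morse--Bott function over $\F_2$ by Ziller \cite{Zil1}. The $m$-fold geodesics have index $(m-1)(n-1)$. They form a copy of the unit tangent bundle, whose Poincar\'e polynomial is $1+s+\dots+s^{2n-1}$ because $\chi(M)=1$. Odd $m$ belong to $\Lm_hM$, while even $m$ and the constant loops belong to $\Lm_1M$. Both claims follow.
\end{proof}

Let $I_X(t)$ be the rank of $H_*(X^t)\to H_*(X)$, and let $B_X(t)$ be the dimension of its kernel.

\begin{lemma}\label{long}
If $F$ has finitely many closed geodesics, there are arbitrarily long intervals in $(0,\infty)$ on which $B_{\Lm_hM}(t)=0$ for all regular values $t$.
\end{lemma}

\begin{proof}
By Theorem \ref{fill}(i), $B_X(t)\le\dim H_*(X^{t+C},X^t)$, which is bounded in $t$ by (F2). For regular values $a,b$ with $b-a>C$, the map $H_*(X^a)\to H_*(X^b)$ has rank $I_X(a)$. Therefore
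\begin{equation}\label{window}
\dim H_*(X^b,X^a)=I_X(b)-I_X(a)+B_X(a)+B_X(b).
\end{equation}

Now let $X$ be the union of the components $\Lm_gM$ for which $g$ is a $p$-th power, and let $X'=\Lm\setminus X$. Then $\Lm_hM\subset X'$, and $X$ consists of $|\Ga|/p$ of the $|\Ga|$ components. By Lemma \ref{betti} and Theorem \ref{fill}(ii), the function
$$D(t)=I_X(pt)-I_\Lm(t)$$
is bounded. The $p$-fold iteration identifies $\Lm^t$ with the fixed set of $\Z_p\subset S^1$ in $X^{pt}$. So (F1) gives $\dim H_*(X^{pb},X^{pa})\ge\dim H_*(\Lm^b,\Lm^a)$. By (\ref{window}) this means
$$B_{X'}(a)+B_{X'}(b)\le D(b)-D(a)+B_X(pa)-B_X(a)+B_X(pb)-B_X(b).$$

Call $t>C$ generic if all $p^kt$, $k\ge0$, are regular. For such $t$ take $a=p^kt$ and $b=p^{k+1}t$, and sum over $0\le k<K$. The right side telescopes. Hence the integers
$$\sum_{k=0}^{K-1}B_{X'}(p^kt)$$
are bounded independently of $t$ and $K$. Choose $t$ and $K$ for which this sum is largest. The sum has the same value on a small interval $U$ around $t$. By maximality, $B_{X'}(p^kt')=0$ for all generic $t'\in U$ and all $k\ge K$. Since $B_{X'}$ is locally constant at regular values, the intervals $p^kU$ have the required property.
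\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Choose $w\in H^1(M)=\operatorname{Hom}(\Ga,\F_p)$ with $w(h)\ne0$, and pull it back by $\gamma\mapsto\gamma(0)$. It is nonzero on every orbit map $S^1\to\Lm_hM$. For each invariant pair $(A,B)$ in $\Lm_hM$, the Leray--Hirsch theorem gives a natural splitting
$$H^*(A,B)=H^*_{S^1}(A,B)\oplus w\,H^*_{S^1}(A,B).$$
By Lemma \ref{betti}, $H^*_{S^1}(\Lm_hM)$ is therefore concentrated in even degrees.

Let $a<b$ be regular values in one of the intervals of Lemma \ref{long}, enclosing a single critical value. Restriction from $\Lm_hM$ to $(\Lm_hM)^a$ and to $(\Lm_hM)^b$ is onto in cohomology. By the splitting it is onto in equivariant cohomology. Thus $H^*_{S^1}((\Lm_hM)^b,(\Lm_hM)^a)$ is a subquotient of $H^*_{S^1}(\Lm_hM)$ and vanishes in odd degrees. The integral equivariant homology of this pair is finitely generated in each degree, so the rational homology vanishes in odd degrees too.

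Let $c\in\Lm_hM$ be any closed geodesic. The iterates $c^{1+kn_c|\Ga|}$ lie in $\Lm_hM$, and the length of one of them lies in the interior of one of our intervals. By (F3), $\oC_q(E,c)=0$ for odd $q$. All connecting maps of the rational equivariant Morse filtration of $\Lm_hM$ then vanish, which gives the stated equality.
\end{proof}

\begin{lemma}\label{stab}
Let $H$ be a normal subgroup of a subgroup $G\subset\Ga$. Let $c$ be a prime closed geodesic on $S^n/H$ whose class generates $H$. Then the stabilizer of $S^1\cdot c$ in $G$ is cyclic.
\end{lemma}

\begin{proof}
Since $[c]$ generates $H$, the preimage of the unit velocity curve of $c$ is a single periodic orbit of the geodesic flow of $S^n$. The stabilizer acts freely on this orbit and commutes with the flow. So it is a finite subgroup of a circle.
\end{proof}

We recall some group theory from Sections 5.3--5.5 of \cite{Wolf}. The Sylow subgroups of $\Ga$ of odd order are cyclic. A non-cyclic subgroup of $\Ga$ all of whose Sylow subgroups are cyclic has a presentation
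\begin{equation}\label{meta}
\langle A,B\mid A^m=B^k=1,\ BAB^{-1}=A^\rho\rangle,\qquad m>1\text{ odd},\quad\gcd((\rho-1)k,m)=1.
\end{equation}
Moreover, the order $e$ of $\rho$ modulo $m$ divides $k$, and each prime divisor of $e$ divides $k/e$. It follows that a non-cyclic $\Ga$ has nontrivial centre. Indeed, it contains $-I$ if its order is even, and $B^e\ne1$ is central if its order is odd.

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that there are finitely many closed geodesics. Choose a central element $h$ of prime order. The cover $M'=S^n/\langle h\rangle$ also has finitely many closed geodesics. By Theorem \ref{T1} and $\bar\beta_0=1$, the minimum of $E$ on $\Lm_hM'$ is attained on exactly one $S^1$-orbit. Since $h$ is central, $\Ga$ acts on $\Lm_hM'$ and preserves $E$. It therefore stabilizes this orbit, and that of the underlying prime geodesic. By Lemma \ref{stab}, $\Ga$ is cyclic, a contradiction.
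\end{proof}

\begin{corollary}\label{gen}
If $F$ is bumpy and has finitely many closed geodesics, then every non-contractible prime closed geodesic $c$ generates $\Ga$ and has even index.
\end{corollary}

\begin{proof}
By Theorem \ref{T2}, $\Ga$ is cyclic. If $n$ is even, then $\Ga=\Z_2$ and $[c]$ generates it. Let $n$ be odd, and let $H\subset\langle[c]\rangle$ have prime order. An iterate of $c$ lifts to a prime closed geodesic $c'$ on $M'=S^n/H$ whose class $h$ generates $H$. As $c'$ is prime and non-degenerate, $\oC_*(E,c')\ne0$.

By Theorem \ref{T1}, the direct sum of the critical modules of $\Lm_hM'$ at the level of $c'$ is a $\Ga$-equivariant subquotient of $H_*^{S^1}(\Lm_hM';\Q)$. The group $\Ga$ acts trivially on the latter, because it lies in a torus acting on $M'$. Hence $\Ga$ stabilizes $S^1\cdot c'$. So $c$ is covered by a single orbit of the geodesic flow of $S^n$, which means that $[c]$ generates $\Ga$.

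In both cases, Theorem \ref{T1} for the class $[c]$ shows that $i(c)$ is even.
\end{proof}

\section{Preliminaries for the proofs of Theorems \ref{T3} and \ref{T4}}

In this section $F$ is bumpy and $\Ga$ is cyclic, possibly trivial.

\subsection{Index iteration for a single closed geodesic}

By the iteration formulae of Bott and Long \cite{Bott,Long}, each closed geodesic $c$ has irrational numbers $\theta_1,\dots,\theta_k$, with $0\le k\le n-1$ and $\hi(c)-2\sum\theta_j\in\Z$, such that
\begin{equation}\label{iter}
i(c^m)=m\hi(c)+\phi(m\theta),\qquad\phi(x)=\sum_{j=1}^k(1-2\{x_j\}).
\end{equation}
The parity of $i(c^m)$ depends only on the parity of $m$. For prime $c$ we call $c^m$ {\it good} if $i(c^m)-i(c)$ is even. So either all iterates are good, or exactly the odd ones are.

If a class contains finitely many closed geodesics, their mean indices are positive. Otherwise all iterates of one of them would have index $0$. The class would then contain infinitely many orbits of local minima but only finitely many orbits of index $1$, which contradicts its connectedness.

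\begin{lemma}\label{one}
Let $\hi(c)>0$ and $e\in\N$. Suppose that $\#\{m\equiv1\ (\mathrm{mod}\ e)\mid i(c^m)=q\}$ is periodic in $q$ for large $q$. Then $i(c^m)=m\hi(c)$ for all $m\equiv1\pmod e$.
\end{lemma}

\begin{proof}
We may assume $k\geq1$. The counting function has mean value $1/(e\hi(c))$, so $\hi(c)$ and $\sum\theta_j$ are rational. Let $\mathbb T$ be the closure of $\Z\theta$ in $(\R/\Z)^k$, and call $\mathbb T\cap\{x_j=0\}$ a wall. Each wall is a closed subgroup of codimension one, so rational points are dense in it. Since $\sum x_j$ takes finitely many values on $\mathbb T$, the function $\phi$ is locally constant on $\mathbb T$ off the walls.

Choose a multiple $P$ of $e$ and of the number of components of $\mathbb T$, such that $P\hi(c)$ is a multiple of the period. Fix $m_0\equiv1\pmod e$. The points $m\theta$ with $m\equiv m_0\pmod P$ and $m$ large are dense in a component $\mathbb T'$ of $\mathbb T$.

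Let $x\in\mathbb T'$ be rational. Take large $m,m'\equiv m_0\pmod P$ with $m\theta$ and $m'\theta$ close to $x$. For $l\ne0$ the point $x+l\theta$ is on no wall. Hence
$$i(c^{m'+l})=i(c^{m+l})+(m'-m)\hi(c)\qquad\text{for }0<|l|\le2k/\hi(c).$$
Put $q=i(c^m)$ and $q'=q+(m'-m)\hi(c)$. By (\ref{iter}), all solutions of $i(c^{m+l})=q$ and of $i(c^{m'+l})=q'$ have $|l|\le2k/\hi(c)$. So these two equations have the same nonzero solutions. By periodicity they have equally many solutions in $e\Z$. Thus $l=0$ solves the second one too, that is, $\phi(m'\theta)=\phi(m\theta)$.

It follows that, off the walls, $\phi$ takes a single value near each rational point of $\mathbb T'$. So $\phi$ does not jump across any wall, and it is constant on the complement of the walls in $\mathbb T'$. Each $x_j$ is uniformly distributed on $\mathbb T'$, so the constant is $0$. In particular $\phi(m_0\theta)=0$.
\end{proof}

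\subsection{Morse-type numbers with a character}

Fix $g\in\Ga$, with $g=1$ if $n$ is even. Fix also a character $\eta:\Ga\to\C^*$ with $\eta(g)=1$. For a prime closed geodesic $c$, call $c^m\in\Lm_gM$ {\it $\eta$-visible} if
$$\eta([c])=(-1)^{i(c^m)-i(c)}.$$
Let $m_q(g,\eta)$ be the number of $\eta$-visible orbits of index $q$ in $\Lm_gM$. Let $\omega=\det$ be the orientation character of $\Ga$.

The space $Y=\Lm_g(S^n/\langle g\rangle)$ is a regular cover of $\Lm_gM$ with group $\Ga/\langle g\rangle$. We use coefficients $\C$, or $\F_\ell$ with a prime $\ell\equiv1\pmod{2|\Ga|}$. In the latter case we identify the groups of $2|\Ga|$-th roots of unity in the two fields. All cohomology groups and exact sequences of $Y$ and its sublevel sets split into $\eta$-eigenspaces, which we call $\eta$-parts.

The orientation line of the negative bundle over $S^1\cdot c^m$ has holonomy $(-1)^{i(c^m)-i(c)}$ (see \cite{Rad2}). So if $m$ is invertible in the field, the orbits over $c^m$ contribute as follows to the $\eta$-part of the local equivariant cohomology: one generator, of degree $i(c^m)$, if $c^m$ is $\eta$-visible, and nothing otherwise.

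Let $J=\N$ for odd $n$, and let $J$ be the set of odd positive integers for even $n$. Put $\varepsilon_q=1$ if $q\in(n-1)J$, and $\varepsilon_q=0$ otherwise. Let $u$ generate $H^2(BS^1)$, and let $\Delta$ be the composite $H^q\to H^{q-1}_{S^1}\to H^{q-1}$ of maps in the Gysin sequence.

\begin{lemma}\label{coh}
The reduced cohomology $\widetilde H^*(Y;\F_\ell)$ has a basis $z_j,y_j$, $j\in J$, of degrees $j(n-1)$ and $j(n-1)+1$. The group $\Ga$ acts on it by $\omega$. Each $z_j$ lifts to $H^*_{S^1}(Y;\F_\ell)$, and $\Delta y_j\ne0$ if $\ell\nmid j$.
\end{lemma}

\begin{proof}
First let $Y=\Lm S^n$. By Menichi \cite{Men}, in characteristic different from $2$ there is such a basis with $\Delta y_j=jz_j$ and $\Delta z_j=0$. In the spectral sequence of $\Lm S^n\to S^n$ these classes lie in $H^0(S^n)\otimes H^{j(n-1)}(\Om S^n)$ and $H^n(S^n)\otimes H^{(j-1)(n-1)}(\Om S^n)$. So $\Ga$ acts on both by $\omega^j=\omega$.

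In the spectral sequence of the Borel construction, $d_2=u\Delta$. The third page consists of the $z_j$ with $\ell\nmid j$, together with the free $\F_\ell[u]$-module on $1$ and on the $z_j,y_j$ with $\ell\mid j$. By Carlsson and Cohen \cite{CC},
$$H_*^{S^1}(\Lm S^n,\mathrm{pt};\F_\ell)\cong\bigoplus_{j\ge1}H_{*-j(n-1)}(\Z_j;\F_\ell),$$
where a generator of $\Z_j$ acts on $\F_\ell$ by $(-1)^{(j-1)(n-1)}$. The dimensions agree with those on the third page. So all later differentials vanish, and the $z_j$ lift.

Now let $n$ be odd and let $g$ have order $o>1$. The $o$-fold iteration $Y\to\Lm S^n/\langle g\rangle$ preserves the fibres of evaluation. Deck transformations have degree one, so on a fibre it is homotopic to the $o$-th power map of $\Om S^n$. This acts by $o^j$ in degree $j(n-1)$. The iteration is therefore an $\F_\ell$-homology equivalence. It is equivariant after an $o$-fold covering of the circle, which does not affect $\F_\ell$-cohomology. Finally, $\Ga$ acts trivially since it lies in a torus.
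\end{proof}

\subsection{Periodicity of the Morse-type numbers}

\begin{theorem}\label{per}
Suppose that the class $[g]$ contains finitely many closed geodesics. Then for all large $q$,
$$m_q(g,\eta)-m_{q-2}(g,\eta)=\begin{cases}\varepsilon_q-\varepsilon_{q-2},&\eta=\omega,\\0,&\eta\ne\omega.\end{cases}$$
\end{theorem}

\begin{proof}
Denote the right side by $\delta_q$. All groups below are $\eta$-parts with $\F_\ell$ coefficients. The prime $\ell$ will be chosen in Step 4. Subscripts $0$ and $1$ mark the sums over degrees congruent to $n-1$ and to $n$ modulo $2$, respectively. Put
$$A^t=H^*_{S^1}(Y^t),\qquad I^t=\operatorname{im}\big(H^*_{S^1}(Y)_0\to A^t_0\big),\qquad Q^t=A_0^t/I^t.$$
These are finitely generated $\F_\ell[u]$-modules. Let $B(t)$ be the dimension of the cokernel of $H^*(Y)_0\to H^*(Y^t)_0$. It is bounded in $t$ by Theorem \ref{fill}(i).

\medskip
{\bf Step 1.} {\it On arbitrarily long intervals, $Q^t$ and $A_1^t$ are free for all regular $t$.}

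The Gysin sequence gives
\begin{equation}\label{gysin}
0\to(A^t/uA^t)^q\to H^q(Y^t)\to(\ker u)^{q-1}\to0.
\end{equation}
By Lemma \ref{coh}, all of $H^*(Y)_0$ lifts equivariantly. So its image in $H^*(Y^t)$ is the image of $I^t$, and
\begin{equation}\label{Bt}
B(t)=\dim Q^t/uQ^t+\dim\ker(u|A_1^t)\ge\operatorname{rank}Q^t.
\end{equation}

Next we show that $\operatorname{rank}Q^t\ge B(t/\ell)$. For any $S^1$-space $Z$, the Leray--Hirsch theorem gives $H^*_{\Z_\ell}(Z)=H^*_{S^1}(Z)\oplus vH^*_{S^1}(Z)$, where $v$ generates $H^1(B\Z_\ell)$ and $v^2=0$. If $\Z_\ell$ acts trivially, reduction modulo $v$ gives a natural isomorphism $H^*_{S^1}(Z)\cong H^*(Z)[u]$.

Since $\ell\equiv1\pmod{|\Ga|}$, iteration identifies the fixed sets of $\Z_\ell$ in $Y$ and $Y^t$ with $Y$ and $Y^{t/\ell}$, compatibly with $\Ga$. By localization, the restriction $A_0^t\to H^*(Y^{t/\ell})_0[u]$ has torsion cokernel. By naturality it maps $I^t$ into the image of $H^*(Y)_0[u]$. Passing to the quotients proves the inequality.

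Thus $B(t)\ge\operatorname{rank}Q^t\ge B(t/\ell)$. Let $U$ be an open interval on which $B$ takes its maximum over regular values. On $\ell^kU$, $k\ge1$, both inequalities are equalities. By (\ref{Bt}), $Q^t$ and $A_1^t$ have no torsion there.

\medskip
{\bf Step 2.} {\it Counting the orbits between two levels.}

Let $t_1<t_2$ be regular values in such an interval. Assume that no closed geodesic of $\Lm_gM$ with length in $(t_1,t_2)$ has multiplicity divisible by $\ell$. Let $a<b$ be regular values in $[t_1,t_2]$ enclosing one critical value, and put $K=H^*_{S^1}(Y^b,Y^a)$.

This module is finite dimensional, hence torsion. So it maps to zero in $A_1^b$ and in $Q^b$. Since $I^b\to I^a$ is onto, the sequence of the pair breaks into
$$0\to A_1^b\to A_1^a\to K_0\to I^b\to I^a\to0,\qquad0\to Q^b\to Q^a\to K_1\to0,$$
where the maps into $K$ raise the degree by one. Write $P(\cdot)$ for Poincar\'e series, and put
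$$G^t=sP(Q^t)+sP(A_1^t)-P(I^t)=(1+s)P(Q^t)+sP(A_1^t)-P(A_0^t).$$
Then $P(K)=G^a-G^b$. Summing over the critical values gives
\begin{equation}\label{tele}
\sum_xs^{i(x)}=G^{t_1}-G^{t_2},
\end{equation}
where $x$ runs over the $\eta$-visible orbits with length in $(t_1,t_2)$.

\medskip
{\bf Step 3.} {\it The coefficients of $(1-s^2)G^t$.}

Let $c_1,\dots,c_r$ be the prime closed geodesics with an iterate in $\Lm_gM$, and let $L_j$ be their lengths. Let $\Sigma$ consist of the slopes $\sigma_j=\hi(c_j)/L_j$ and of the number $\alpha$ given by Theorem \ref{fill} for $S^n/\langle g\rangle$ and $\F_\ell$. All elements of $\Sigma$ lie between two positive bounds independent of $\ell$.

The kernel of $H_q(Y^t)\to H_q(Y)$ is a quotient of $H_{q+1}(Y^{t+C},Y^t)$. So by (\ref{iter}) and Theorem \ref{fill} there is $C_1$, independent of $\ell$, with the following property. Suppose that
\begin{equation}\label{quiet}
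|q-\sigma t|>C_1\qquad\text{for all }\sigma\in\Sigma.
\end{equation}
Then in degrees $q-2,q-1,q$ the group $H^*(Y^t)$ is zero if $q>\alpha t$, and is isomorphic to $H^*(Y)$ by restriction if $q<\alpha t$.

Let $t$ be as in Step 1. Assume (\ref{quiet}), and that $[q-3,q]$ contains no multiple of $\ell(n-1)$. We claim:
\begin{equation}\label{coef}
\text{the coefficient of $s^q$ in $(1-s^2)G^t$ is $0$ if $q>\alpha t$, and $-\delta_q$ if $q<\alpha t$.}
\end{equation}
The space $Q^t/uQ^t$ embeds in the cokernel of $H^*(Y)\to H^*(Y^t)$. So the free module $Q^t$ has no generators in degrees $q-1,q$, and contributes nothing. For $A^t$ we use
$$(1-s^2)P(A^t)=P(A^t/uA^t)-s^2P(\ker u)$$
together with (\ref{gysin}). If $q>\alpha t$ or $\eta\ne\omega$, all relevant terms vanish. Otherwise, by Lemma \ref{coh}, each relevant $z_j$ contributes one dimension to $A^t/uA^t$, and each relevant $y_j$ contributes one dimension to $\ker u$. Both contributions have degree $j(n-1)$, so they belong to $A_0^t$. This proves (\ref{coef}).

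\medskip
{\bf Step 4.} {\it Recurrence.}

Put $a=\frac12\min L_j$. Fix $q$ so large that $q>C_1+4+\sigma a$ for all $\sigma\in\Sigma$ and all $\ell$. Choose $b$, not a multiple of any $L_j$, such that $\sigma b>q+C_1+n+1$ for all $\sigma\in\Sigma$ and all $\ell$. By (\ref{iter}), every orbit of index at most $q$ has length less than $b$. Now choose a prime $\ell\equiv1\pmod{2|\Ga|}$ with $\ell>q$ and $\ell L_j>b$ for all $j$.

Consider the numbers $T$ for which, up to a prescribed small error,
\begin{itemize}
\item each $T/L_j$ is an integer $k_j$ divisible by $2\ell|\Ga|$;
\item $T\theta/L_j$ is an integer for each number $\theta$ occurring in (\ref{iter}) for $c_j$;
\item each $\sigma T$, $\sigma\in\Sigma$, is an integer $D_\sigma$ divisible by $2\ell(n-1)$.
\end{itemize}
These are return times of a linear flow on a torus, so they meet every sufficiently long interval. We can thus take $T$ arbitrarily large with $t_1=T+a$ and $t_2=T+b$ in an interval of Step 1.

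If the error is small, the orbits with length in $(t_1,t_2)$ are the $c_j^{k_j+m}$ with $c_j^m\in\Lm_gM$ and $0<mL_j<b$. Their multiplicities are prime to $\ell$. By (\ref{iter}),
$$i(c_j^{k_j+m})=D_{\sigma_j}+i(c_j^m),$$
so $c_j^{k_j+m}$ is $\eta$-visible exactly when $c_j^m$ is. Let $m_q^\sigma$ be the part of $m_q(g,\eta)$ coming from geodesics of slope $\sigma$.

For large $T$ the numbers $D_\sigma$ are far apart. The degree $D_\sigma+q$ then satisfies the assumptions of (\ref{coef}) at both $t_1$ and $t_2$, and it lies in $(\alpha t_1,\alpha t_2)$ exactly when $\sigma=\alpha$. Multiply (\ref{tele}) by $1-s^2$ and compare coefficients in this degree. We obtain $m_q^\sigma-m_{q-2}^\sigma=\delta_q$ for $\sigma=\alpha$, and $0$ for the other $\sigma$. Summing over $\Sigma$ proves the theorem.
\end{proof}

\section{Proofs of Theorems \ref{T3} and \ref{T4}}

\begin{proof}[Proof of Theorem \ref{T3}]
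Let $G$ be the centralizer of $h$. Since it is not cyclic, $n$ is odd, and so $n\ge5$ and $\omega=1$. Suppose that $[h]$ contains finitely many closed geodesics. The same is then true on every cover $S^n/H$ with $h\in H$. Let $q$ be a large multiple of $n-1$, so that $\varepsilon_q-\varepsilon_{q-2}=1$.

\medskip
{\bf Case 1:} {\it For some prime $p$, a Sylow $p$-subgroup $P$ of $G$ is not cyclic.}

On $S^n/\langle h\rangle$, Theorem \ref{per} gives $m_q(h,1)-m_{q-2}(h,1)=1$. The group $P$ permutes the good orbits of class $h$ of any given index. By Lemma \ref{stab} it fixes none of them. So both Morse-type numbers are divisible by $p$, a contradiction.

\medskip
{\bf Case 2:} {\it All Sylow subgroups of $G$ are cyclic.}

By (\ref{meta}), $G$ has a normal, non-central subgroup $\langle a\rangle$ of odd prime order. The group $H=\langle a\rangle\times\langle h\rangle$ is normal in $G$. It is cyclic, being abelian with cyclic Sylow subgroups. We work on $S^n/H$, with a character $\eta$ of $H$ whose kernel is $\langle h\rangle$.

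Since $\eta$ has odd order, the difference $f_k=m_k(h,1)-m_k(h,\eta)$ counts the good orbits $c^m$ of class $h$ and index $k$ with $[c]\notin\langle h\rangle$. For these, $[c]$ generates $H$. The group $G$ permutes them. By Lemma \ref{stab} each stabilizer is cyclic, and it contains $a$. So it lies in the centralizer $C_G(a)$. Hence every $f_k$ is divisible by $[G:C_G(a)]>1$. But Theorem \ref{per} gives $f_q-f_{q-2}=1$, again a contradiction.

\medskip
For the last assertion, take for $h$ a nontrivial central element of $\Ga$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We may assume that the number $\nu$ of closed geodesics is finite. Then $\Ga$ is cyclic by Theorem \ref{T2}. Let $\mathcal P_0$ and $\mathcal P_1$ be the sets of contractible prime closed geodesics with index congruent to $n-1$ and to $n$ modulo $2$, respectively.

We take $g=1$ and write $m_q(\eta)=m_q(1,\eta)$. An iterate of a contractible prime geodesic is $\eta$-visible exactly when it is good. By Corollary \ref{gen}, a contractible iterate $x$ of a non-contractible prime geodesic $c$ is $\eta$-visible exactly when $\eta([c])=(-1)^{i(x)}$. Here $[c]$ generates $\Ga$, and $\omega([c])=(-1)^{n-1}$. This has two consequences.

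\medskip
(a) For $q\equiv n\pmod 2$, $m_q(\omega)$ counts the good iterates of index $q$ of the elements of $\mathcal P_1$.

(b) For $q\equiv n-1\pmod 2$ and $\eta\ne\omega$, $m_q(\eta)$ counts those of the elements of $\mathcal P_0$.
\medskip

By Rademacher \cite{Rad1}, the numbers $b_q=\dim H_q^{S^1}(\Lm S^n,S^n;\C)$ have as generating series $s^{n-1}$ times the right side of (\ref{beta}). As in the proof of Lemma \ref{coh}, $\Ga$ acts by $\omega$ on $H_*(\Lm S^n,S^n;\C)$, and hence on the equivariant groups. The Morse relations are therefore
\begin{equation}\label{morse}
m_q(\omega)=b_q+r_q+r_{q-1},\qquad m_q(\eta)=r_q^\eta+r_{q-1}^\eta\quad(\eta\ne\omega).
\end{equation}
Here $r_q$ and $r_q^\eta$ are non-negative and vanish for $q<0$. They are bounded, since all mean indices are positive.

\medskip
{\bf Step 1:} {\it Proof of (ii) and (iii).}

For a prime closed geodesic $c$ let $x$ be its first contractible iterate. Put $a_c(m)=(-1)^{i(x^m)-n+1}$ if $x^m$ is $\omega$-visible, and $a_c(m)=0$ otherwise. This sequence has period $2$. For real $y$ put
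$$\chi(y)=\sum_{q\le y}(-1)^{q-n+1}m_q(\omega)=\sum_c\ \sum_{i(x^m)\le y}a_c(m),\qquad\beta(y)=\sum_{q\le y}b_q.$$
Each is a multiple of $y$ plus a bounded remainder. We compute the mean values of the remainders over $[0,y]$ as $y\to\infty$.

By equidistribution, $\phi(m\theta)$ has mean zero along the even integers and along the odd integers. So replacing $i(x^m)$ by $m\hi(x)$ does not change the mean value. With $z=y/\hi(x)$, the inner sum then becomes
$$a_c(1)\left[\frac{z+1}2\right]+a_c(2)\left[\frac z2\right],$$
whose remainder has mean $-\frac12a_c(2)$. Next, the counting function of a progression $k,k+e,k+2e,\dots$ has a remainder with mean $\frac12-\frac ke$. So the remainder of $\beta$ has mean
$$\Big(\frac12-\frac{n-1}2\Big)+\Big(\frac12-\frac{n-1+d}d\Big)=-\frac N2.$$

By (\ref{morse}), $\chi(y)-\beta(y)=(-1)^{q-n+1}r_q$ with $q=[y]$. This is bounded, so the linear terms agree, and its mean is $\frac12(N-\sum_ca_c(2))$. It is at most $0$ for $q\equiv n$, and at most $m_{q+1}(\omega)$ for $q\equiv n-1$. Taking means and using (a) gives
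\begin{equation}\label{ineq}
N\le\sum_ca_c(2)+R,\qquad R=\sum_{c\in\mathcal P_1}\frac{1+|a_c(2)|}{\hi(c)}.
\end{equation}
A geodesic $c\notin\mathcal P_1$ contributes at most $1$ to the right side. For $c\in\mathcal P_1$ we have $a_c(2)=-|a_c(2)|$, so $c$ contributes at most $1$ if $\hi(c)\ge1$. This proves (ii).

Part (iii) follows from (ii) and Corollary \ref{gen}, because a geodesic which generates $\Ga$ has an iterate in every class.

\medskip
{\bf Step 2:} {\it Proof of (i).}

Suppose that $\nu<N$. Then some $c\in\mathcal P_1$ has $0<\hi(c)<1$, and so $R>1$. By Theorem \ref{per}, $m_q(\omega)$ is constant for large $q\equiv n$. By (a), the constant is $R$. If $\mathcal P_1=\{c\}$, Lemma \ref{one} would give $\hi(c)=i(c)\in\Z$. Hence $\#\mathcal P_1\ge2$.

Let $f_q$ be the number of good iterates of index $q$ of the elements of $\mathcal P_0$. We claim that $f_q$ is eventually periodic and takes a value greater than $1$.

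If $\Ga=1$, then $f_q=m_q(\omega)\ge b_q$ for $q\equiv n-1$. The claim follows from Theorem \ref{per}, since $b_q$ takes the value $2$.

If $\Ga\ne1$, choose $\eta\ne\omega$. By Theorem \ref{per}, for large $q$ the number $m_q(\eta)$ equals a constant $R_0$ when $q\equiv n-1$, and a constant $R_1\ge R$ when $q\equiv n$. The alternating partial sums of $m_q(\eta)$ are bounded by (\ref{morse}), so $R_0=R_1>1$. The claim now follows from (b).

If $\mathcal P_0$ had at most one element, Lemma \ref{one} would give $f_q\le1$ for all $q$. So $\#\mathcal P_0\ge2$, and $\nu\ge4$.

Finally, if $\Ga\ne1$ there are also two non-contractible prime closed geodesics, as in \cite{LLX}. Indeed, suppose that $c$ is the only one. Its good iterates in the class $[c]$ are those with $m\equiv1\pmod e$, for some $e$. By Theorem \ref{T1}, exactly $\bar\beta_q$ of them have index $q$. Lemma \ref{one} then makes all their indices positive, which contradicts $\bar\beta_0=1$. Hence $\nu\ge6$.
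\end{proof}

\section{Appendix}

We prove Theorem \ref{fill}. As in \cite{CDZ}, we treat based loops first and pass to free loops by a Mayer--Vietoris argument. Identity (\ref{assoc}) below plays the role of their square of cuts. The coefficients lie in any field $\K$. The letter $C$ denotes constants which depend only on $(M,F)$ and may grow from line to line.

In this section superscripts denote open sublevel sets of the length. We use Moore paths, so that concatenation is associative. Neither convention changes the homology of sublevel sets, as one sees by passing to geodesic polygons and reparametrizing.

Let $\Om$ be the space of loops in $S^n$ based at a point $*$. Then $H_*(\Om)=\K[x]$ with $\deg x=n-1$. Filter $\Pi=\Om\times\Om$ by total length, and give it the product $(a,b)(a',b')=(aa',b'b)$. For $y\in H_*(\Om^t)$ write $y_1=y\times1$ and $y_2=1\times y$. Fix an integral cycle representing $x$, and put $\delta=x_1-x_2$.

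\begin{lemma}\label{div}
For each $y\in H_q(\Om^t)$ there are $V(y),V'(y)\in H_{q-n+1}(\Pi^{t+C})$ such that
$$V(y)\,\delta=y_1-y_2=\delta\,V'(y)\qquad\text{in }H_q(\Pi^{t+2C}).$$
\end{lemma}

\begin{proof}
Let $Z$ be the space of pairs $(a,b)$, where $a$ is a path from $*$ to some point $e(a,b)$ and $b$ is a path from that point to $*$. Then $e^{-1}(*)=\Pi$. Sliding the cut point along a loop shows that $y_1-y_2$ vanishes in $H_q(Z^t)$.

Cover $S^n$ by two open discs $D_\pm$ containing $*$, whose intersection is a band $D\simeq S^{n-1}$. Choose paths $\tau_\pm(z)$ in $D_\pm$ from $*$ to $z\in D_\pm$, continuous in $z$ and constant for $z=*$. We take them and their reverses $\bar\tau_\pm$ of bounded length. The family $\tau_+\bar\tau_-$ over $D$ represents $x$. So the map
$$f=(\tau_+\bar\tau_-,\ \tau_-\bar\tau_+):D\to\Pi$$
represents $\delta$, already in the integral homology of some $\Pi^C$. On $e^{-1}(D_\pm)$ define $r_\pm(a,b)=(a\bar\tau_\pm,\tau_\pm b)\in\Pi$. On $e^{-1}(D)$, cancelling $\bar\tau_+\tau_+$ gives a homotopy from $r_+\cdot(f\circ e)$ to $r_-$. These maps and this homotopy add at most $C$ to the length.

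By the Mayer--Vietoris sequence of $Z^t$, there is a class $\zeta$ over $D$ whose image is $0$ over $D_+$ and $y_1-y_2$ over $D_-$. Since $(r_+)_*\zeta=0$, the K\"unneth formula gives
$$(r_+,e)_*\zeta=V\times[S^{n-1}]\quad\text{in }H_q(\Pi^{t+C}\times D)$$
for some $V$. Hence $y_1-y_2=(r_-)_*\zeta=V\delta$.

The exchange of the two factors of $\Pi$ preserves length, reverses products, and changes the signs of $\delta$ and $y_1-y_2$. Applying it to $V$ gives $V'$ up to sign.
\end{proof}

Let $\lambda_j$ be the infimum of the $t$ for which $x^j$ comes from $H_*(\Om^t)$.

\begin{lemma}\label{based}
There is $\mu\in[C^{-1},C]$ with $|\lambda_j-j\mu|\le C$ for all $j$. Every class in $H_*(\Om^t)$ which vanishes in $\Om$ vanishes in $\Om^{t+C}$.
\end{lemma}

\begin{proof}
Let $\mathcal A^t$ be the normalized chain complex of $\Om^t$. The shuffle map
$$\sum_{a+b=t}\mathcal A^a\otimes\mathcal A^b\longrightarrow C_*(\Pi^t)$$
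respects products, with the opposite product in the second factor. It is a quasi-isomorphism. For finite unions of rectangles $\Om^a\times\Om^b$ this follows from the Eilenberg--Zilber and Mayer--Vietoris theorems, and in general by a direct limit. We compute in the complex on the left.

Since cycles have compact support, $x^j$ is nonzero in $H_*(\Om,\Om^{\lambda_j})$. So there is a cocycle $\psi_j$ of degree $j(n-1)$ which vanishes on $\mathcal A^{\lambda_j}$ and has $\psi_j(x^j)=1$. Then $\psi_j\otimes\mathrm{id}$ induces maps
$$S_j:H_*(\Pi^t)\to H_{*-j(n-1)}(\Om^{t-\lambda_j}).$$

Let $\xi$ represent $x^m$. Comparing coefficients in Lemma \ref{div} shows that in $H_*(\Pi)$ both $V(\xi)$ and $V'(\xi)$ have the form
\begin{equation}\label{geom}
\sum_{i+j=m-1}\pm\,x^i\times x^j.
\end{equation}
So $S_iV(\xi)$ represents $\pm x^j$ when $m=i+j+1$. Together with concatenation this gives
$$\lambda_{i+j}\le\lambda_i+\lambda_j\le\lambda_{i+j+1}+C\le\lambda_{i+j}+\lambda_1+C.$$
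As $\lambda_1\le C$, Fekete's lemma gives $j\mu\le\lambda_j\le j\mu+C$, where $\mu=\lim\lambda_j/j\le C$. The space $\Om^{C+1}$ has the homotopy type of a finite dimensional manifold. So $\lambda_{j_0}\ge C+1$ for some $j_0$ independent of $\K$, and $\mu\ge1/j_0$.

Now let $y\in H_q(\Om^t)$ vanish in $\Om$. Put $j=[q/(n-1)]$, and let $\xi$ represent $x^{j+1}$ at the level $\lambda_j+\lambda_1+1$. By Lemma \ref{div} and associativity,
\begin{equation}\label{assoc}
(y_1-y_2)V'(\xi)=V(y)\,\delta\,V'(\xi)=V(y)(\xi_1-\xi_2)\qquad\text{in }H_*(\Pi^{t+\lambda_j+C}).
\end{equation}
Apply $S_j$ to cycles representing the four outer terms.
\begin{itemize}
\item In $V(y)\xi_1$ the first factors have degree at least $(j+1)(n-1)$, so the result is zero.
\item In $V(y)\xi_2$ they have degree at most $q-n+1<j(n-1)$, so the result is zero.
\item In $y_1V'(\xi)$ they have the form $ya$. Since $q\ge j(n-1)$, only $0$-chains $a$ matter. Then $ya$ is a boundary in $\Om$, and $\psi_j(ya)=0$.
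\item The term $y_2V'(\xi)$ gives $\pm S_j(V'(\xi))\cdot y$.
\end{itemize}
Hence $S_j(V'(\xi))\cdot y=0$ in $H_q(\Om^{t+C})$. Here $S_j(V'(\xi))$ lies in $H_0(\Om^C)$, and it has augmentation $\pm1$ by (\ref{geom}). Loops of length less than $C$ can be shortened into a compact family of geodesic polygons, so they all contract within one larger sublevel set. Thus $S_j(V'(\xi))=\pm1$ at a bounded level, and $y$ vanishes in $\Om^{t+C}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fill}]
Put $\alpha=(n-1)/\mu$. Say that a space $X$ of loops has property (P) if, for a constant $C$ independent of $\K$,
\begin{align}
H_q(X^t)\to H_q(X^{t+C})\quad&\text{is zero for }q\ge\alpha t+C,\label{P1}\\
H_q(X,X^t)\to H_q(X,X^{t+C})\quad&\text{is zero for }q\le\alpha t-C.\label{P2}
\end{align}
By Lemma \ref{based}, $\Om$ has (P). In the range of (\ref{P1}), every class vanishes in $\Om$, and hence in $\Om^{t+C}$. In the range of (\ref{P2}), the boundary of a relative class vanishes in $\Om^{t+C}$. The image of the class then comes from $H_q(\Om)$, all of which is represented in $\Om^t$.

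For an open set $U\subset M$ let $X_U$ be the space of loops starting in $U$. Let $U$ be small and convex for the round metric. Then $X_U$ is homotopy equivalent to a disjoint union of $|\Ga|$ copies of $\Om$, by maps and homotopies which add a bounded amount of length. So $X_U$ has (P).

Suppose that $X_U$, $X_V$ and $X_{U\cap V}$ have (P). Take an absolute or relative class of $X_{U\cup V}$ in the range of (\ref{P1}) or (\ref{P2}), with a larger constant. Its Mayer--Vietoris boundary vanishes after a bounded increase of the level. The class then comes from $X_U$ and $X_V$, and it vanishes after a second bounded increase. So $X_{U\cup V}$ has (P). By induction on the number of convex sets in a union, $\Lm$ has (P).

Assertion (ii) follows directly from (P). For (i), let $y\in H_q(\Lm^t)$ vanish in $\Lm$. If $q\ge\alpha t+C$, apply (\ref{P1}). Otherwise $q+1\le\alpha t'-C$ for $t'=t+(2C+1)/\alpha$. The image of $y$ in $H_q(\Lm^{t'})$ is the boundary of a class in $H_{q+1}(\Lm,\Lm^{t'})$. By (\ref{P2}), $y$ vanishes in $\Lm^{t'+C}$.
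\end{proof}

\end{document}
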